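\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ct}{\chi_{top}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Boundedness of symplectic $8$-manifolds with $b_2=1$ and a Hamiltonian circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Up to diffeomorphism, only finitely many closed symplectic $8$-manifolds with $b_2=1$ admit a non-trivial Hamiltonian circle action. They are all simply connected, with Todd genus one and no cohomology in odd degrees. Nothing is assumed about the fixed point set, the stabilizers, the index or the Euler characteristic.
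\end{abstract}

\tableofcontents

\section{Introduction}

Smooth complex Fano varieties of a given dimension form finitely many deformation families \cite{KMM}. This was first proved for prime Fano varieties, those with $b_2=1$ \cite{Ca,Na}. The symplectic counterpart of a Fano variety is a positive monotone manifold, and these are not bounded in general: the examples of \cite{FP} have arbitrarily large volume (see \cite{KSZ}). Godinho, Lindsay and Sabatini asked whether boundedness is restored by a Hamiltonian torus action with isolated fixed points. In particular they asked whether there are then finitely many complex cobordism classes, and finitely many diffeomorphism types, in each dimension \cite[Question 1]{GLS}.

A closed symplectic manifold with $b_2=1$ and a non-trivial Hamiltonian $S^1$-action is automatically positive monotone. In dimension $6$, Tolman showed that it has the cohomology ring and Chern classes of one of four prime Fano threefolds \cite{T}. The known results in dimension $8$ all restrict the action. Actions with five fixed points are treated in \cite{GS,JT}, and $T^2$-actions with six fixed points in \cite{GLS}. For isolated fixed points and index greater than one, \cite{GLS} shows that each value of $b_4$ allows finitely many Chern numbers, and bounds $b_4$ when the action has a positive multigraph. For semi-free actions on simply connected manifolds, Lindsay determined the fixed components and proved $b_4\leq 14$, as a step in classifying prime Fano fourfolds with a semi-free $\C^*$-action \cite{L2}. In arbitrary dimension, Konstantis, Sabatini and Zoller bound the Chern numbers of positive monotone GKM$_3$ spaces in terms of the Euler characteristic \cite{KSZ}.

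Our main result applies to every Hamiltonian circle action. It is proved in Theorem \ref{finite}.

\begin{mainthm}\label{A}
There are finitely many diffeomorphism types of closed symplectic $8$-manifolds with $b_2=1$ that admit a non-trivial Hamiltonian $S^1$-action. There are also finitely many possibilities for the integral cohomology ring together with the total Chern class, and hence for the complex cobordism class.
\end{mainthm}

This answers the two questions above for $8$-manifolds with $b_2=1$, and it shows that the fixed points need not be isolated. The theorem covers index one. That case does not arise for semi-free actions \cite{L2}, but for general actions a numerical candidate with $b_4=14$ and $c_1^4=86$ appears in \cite{L3}.

Theorem \ref{A} is deduced from the next result. Statements a) and b) are proved in Theorem \ref{components}, statement c) in Theorem \ref{bfour}, and statement d) in Theorem \ref{volume}.

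\begin{mainthm}\label{B}
There is a constant $C$ such that the following hold for every closed symplectic $8$-manifold $M$ with $b_2(M)=1$ and a non-trivial Hamiltonian $S^1$-action.
\begin{itemize}
\item[a).] $M$ is simply connected and has Todd genus $1$. Its integral cohomology is torsion-free and lies in even degrees.
\item[b).] Up to scaling, every fixed component of positive dimension is symplectomorphic to $\CP^1$, $\CP^2$, $\CP^1\times\CP^1$ or $\CP^3$ with the standard monotone form.
\item[c).] $b_4(M)\leq C$. If the fixed points are isolated then $b_4(M)\leq 11$.
\item[d).] $\int_M c_1^4\leq C$.
\end{itemize}
\end{mainthm}

We do not compute $C$, and we do not classify the manifolds or their symplectic forms. The classification is open for prime Fano fourfolds as well \cite[Question 1.1]{L3}. For these we obtain the following, which is proved in Theorem \ref{fano}.

\begin{mainthm}\label{Cthm}
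A smooth complex prime Fano fourfold $X$ with a non-trivial $\C^*$-action has $h^{p,q}(X)=0$ for all $p\neq q$, and it is a compactification of $\C^4$.
\end{mainthm}

The main difficulty is that the weights of the action are unbounded, even on $\CP^4$. So neither the number of terms in a localization formula nor their size is controlled at the outset.

Section \ref{secexc} deals with isotropy submanifolds of dimension $6$. In the algebraic setting the Lefschetz hyperplane theorem shows that such a submanifold has $b_2=1$ \cite[Proposition 4.2]{L3}. We reach the same conclusion with the Brunn-Minkowski inequality, and then apply Tolman's theorem. In Section \ref{secfix} we determine the fixed components of all other actions. The main point there is to exclude fixed surfaces of positive genus.

In Section \ref{secb} we bound $b_4$. Only boundedly many isotropy submanifolds meet any one regular level of the Hamiltonian. On the other hand, if one starts at an isolated fixed point and follows the largest weight, monotonicity forces one to cross the central level within two steps.

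In Section \ref{secvol} we bound the volume. Along a sequence of examples with volume tending to infinity, some weights must become negligible compared with the length of the moment image. We show that these small weights satisfy the rigidity formula for the $\chi_y$-genus by themselves. Since $b_2=1$, the resulting formulas for the Todd genus and the signature have very few negative terms. This determines where the small weights are, and leads to a contradiction.

\section{Preliminaries}

Manifolds are closed and connected, and dimensions are real unless stated otherwise. We use \emph{bounded} to mean bounded by a constant independent of the manifold and of the action.

\subsection{Hamiltonian $S^1$-actions}

Let $(M,\omega)$ be a symplectic $2n$-manifold with a non-trivial Hamiltonian $S^1$-action. After dividing by the kernel we assume that the action is effective. Put $x=[\omega]$. We choose the Hamiltonian $H$ so that the non-zero weights at its minimum are positive and $H(M)=[0,\delta]$. Reversing the action changes the signs of the weights and replaces $H$ by $\delta-H$.

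Let $F$ be a fixed component. We write $H_F=H(F)$, we let $\lambda_F$ and $\lambda_F^+$ be the numbers of negative and positive weights, and we let $\sigma_F$ be the sum of the weights. The summand of weight $m$ of the normal bundle is $N_{F,m}$. The non-zero weights are denoted $w_j$ and the corresponding Chern roots $n_j$. Setting the equivariant parameter $u$ equal to $1$, the equivariant Euler class is $e_F=\prod_j(w_j+n_j)$. The class $-x$ has an equivariant extension $\xi$ with $\xi|_F=H_Fu-x$.

We use the following standard facts.

\begin{theorem}\label{standard}
\begin{itemize}
\item[a).] \cite{Ki} $b_i(M)=\sum_F b_{i-2\lambda_F}(F)$. With real coefficients, $H$ is equivariantly perfect, $H^*_{S^1}(M)$ injects into the equivariant cohomology of the fixed set, and $H^*(M)=H^*_{S^1}(M)/(u)$.
\item[b).] \cite{Li} The inclusion of either extremal component induces an isomorphism on $\pi_1$.
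\item[c).] \cite[Lemma 3.1]{T} $\lambda_F\leq\sum_{H_{F'}<H_F}(\frac12\dim F'+1)$.
\item[d).] \cite{De} If the fixed set consists of a point and a component of codimension $2$, then up to scaling $M$ is symplectomorphic to $\CP^n$ and that component to $\CP^{n-1}$.
\end{itemize}
\end{theorem}

If $P$ is a polynomial of degree at most $n$ whose coefficient in degree $n$ is $c$, the ABBV localization formula \cite{AB,BV} gives
\begin{equation}\label{abbv}
\sum_F\int_F\frac{P(H_F-x)}{e_F}=c\int_Mx^n .
\end{equation}
Suppose that $F$ is a surface of area $k$, with normal degrees $d_j=\int_Fn_j$. Its term in (\ref{abbv}) is
\begin{equation}\label{surfterm}
-\frac{1}{\prod_jw_j}\Big(kP'(H_F)+P(H_F)\sum_j\frac{d_j}{w_j}\Big).
\end{equation}
For a regular value $t\in(0,\delta)$, the Duistermaat-Heckman formula \cite{DH} for the volume of the reduced space gives
\begin{equation}\label{dh}
0<\int_{M_t}\omega_t^{n-1}=\sum_{H_F<t}\int_F\frac{(t-H_F+x)^{n-1}}{e_F}.
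\end{equation}

\begin{definition}
A stratum is a component $Z$ of $M^{\Z_m}$, for some $m\geq1$, on which the circle acts non-trivially. Its order $m_Z$ is the order of its generic stabilizer.
\end{definition}

Thus $M$ is the stratum of order $1$. A fixed component which meets a stratum is contained in it. If $\pm m$ is a weight at $F$, then $F$ lies in a unique stratum of order $m$. A gradient sphere with stabilizer $\Z_m$ joining $F$ to $F'$ has area $|H_F-H_{F'}|/m$. Hence, when $x$ is integral, the values $H_F$ are integers, and those with $F\subset Z$ are congruent modulo $m_Z$.

We also need two classification results in lower dimensions.

\begin{theorem}\label{lowdim}
\begin{itemize}
\item[a).] \cite{OO,Sa} A positive monotone symplectic $4$-manifold is, up to scaling, symplectomorphic to a del Pezzo surface with an anticanonical K\"ahler form.
\item[b).] \cite{T} A symplectic $6$-manifold with $b_2=1$ and a non-trivial Hamiltonian $S^1$-action has the cohomology ring and Chern classes of $\CP^3$, $Q^3$, $V_5$ or $V_{22}$. In particular its odd Betti numbers vanish, $c_3=4$, $c_1c_2=24$ and $c_1^3\leq64$.
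\end{itemize}
\end{theorem}

\subsection{Formulas coming from the $\chi_y$-genus}

For an almost complex manifold $F$ put $\td_y(F)=\td(F)\sum_py^p\ch(\Lambda^pT^*F)$. For a complex vector bundle $V$ put $\chi_y(F,V)=\int_F\td_y(F)\ch(V)$ and $\chi(F,V)=\chi_0(F,V)$. The rigidity of the $\chi_y$-genus \cite[Section 5.7]{HBJ} is the following identity of rational functions of $t$:
\begin{equation}\label{rigid}
\sum_F\int_F\td_y(F)\prod_j\frac{1+yt^{w_j}e^{-n_j}}{1-t^{w_j}e^{-n_j}}=\chi_y(M).
\end{equation}
Its constant term at $t=0$ gives $\chi_y(M)=\sum_F(-y)^{\lambda_F}\chi_y(F)$.

Modulo $t^2$, a factor of weight $1$ is $1+(1+y)te^{-n_j}$ and a factor of weight $-1$ is $-y-(1+y)te^{n_j}$. All other factors are constant. So the coefficient of $t$ gives
\begin{equation}\label{linear}
\sum_F(-y)^{\lambda_F}\chi_y(F,N_{F,1}^*)=\sum_F(-y)^{\lambda_F-1}\chi_y(F,N_{F,-1}).
\end{equation}
For isolated fixed points this is a well-known identity; see \cite{JT}. The coefficients of $y^0$ and $y^1$, and the value at $y=-1$, are
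\begin{gather}
\chi(M_{\min},N_{M_{\min},1}^*)=\sum_{\lambda_F=1}\chi(F,N_{F,-1}),\label{yzero}\\
\begin{split}
\sum_{\lambda_F=2}\chi(F,N_{F,-1})={}&\sum_{\lambda_F=1}\big(\chi(F,N_{F,1}^*)+\chi(F,T^*F\otimes N_{F,-1})\big)\\
&-\chi(M_{\min},T^*M_{\min}\otimes N_{M_{\min},1}^*),
\end{split}\label{yone}\\
\sum_F\ct(F)\big(\rk N_{F,1}-\rk N_{F,-1}\big)=0.\label{yminus}
\end{gather}
We will also apply these to the action of $S^1/\Z_{m_Z}$ on a stratum $Z$. In that case the weights $\pm1$ become $\pm m_Z$, and $\lambda_F$ is computed in $Z$.

\subsection{The case $b_2(M)=1$}

From now on $\dim M=8$ and $b_2(M)=1$. We scale $\omega$ so that $x$ generates $H^2(M,\Z)$ modulo torsion. Write $c_1(M)=\iota x$ and $d=\int_Mx^4$. The equivariant first Chern class is a linear combination of $u$ and $\xi$, so
\begin{equation}\label{wsf}
\sigma_F=\sigma_{\min}-\iota H_F,
\end{equation}
where $\sigma_{\min}$ and $\sigma_{\max}$ denote the weight sums at the two extrema. The upper bound in the next lemma is Hattori's argument \cite{Ha}.

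\begin{lemma}\label{index}
$1\leq\iota\leq5$.
\end{lemma}
\begin{proof}
As $\sigma_{\min}>0>\sigma_{\max}$, we have $\iota>0$. Let $0<i<\iota$. Up to a power of $t$, the equivariant index of a line bundle with first Chern class $-ix$ is
$$\sum_F\int_F\frac{t^{i\sigma_F/\iota}e^{-ix}\td(F)}{\prod_j(1-t^{w_j}e^{-n_j})}.$$
Each term tends to $0$ as $t\to0$ and as $t\to\infty$. The sum is a finite linear combination of powers of $t$, so it vanishes. Hence the quartic polynomial $i\mapsto\int_Me^{-ix}\td(M)$ has at least $\iota-1$ roots.
\end{proof}

Put $F_0=M_{\min}$. If $F_0$ is a point, Theorem \ref{standard}a) gives a unique component $F_1$ with $\lambda_{F_1}=1$, and we denote its negative weight by $-w$. If $\dim F_0>0$ there is no such component, and we put $F_1=F_0$ and $w=0$. We call $\{F_0,F_1\}$ the \emph{lower end}. Reversing the action defines the \emph{upper end} $\{F_0',F_1'\}$ and the number $w'$.

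Any other fixed component has $\lambda_F\geq2$ and $\lambda^+_F\geq2$. It is therefore an isolated point with two negative and two positive weights. We call it a \emph{middle point}.

\begin{lemma}\label{ends}
We have $H_{F_1}=w$, and $H_F>w$ for every $F$ outside the lower end. If $F_0$ is a point, the negative normal bundle of $F_1$ has first Chern class $x$. Otherwise $b_2(F_0)=1$ and $x$ generates $H^2(F_0,\Z)$ modulo torsion.
\end{lemma}
\begin{proof}
Components with $\lambda_F\geq2$ contribute cells of dimension at least $4$, which do not affect $H_2$. This settles the case $\dim F_0>0$.

Let $F_0$ be a point. By Theorem \ref{standard}c), $F_1$ is the only component on the lowest positive critical level. The sublevel set just above it is homotopy equivalent to the Thom space of the negative normal bundle. So $H_2(M,\Z)$ is generated by a gradient sphere from $F_0$ to $F_1$, and its area $H_{F_1}/w$ equals $1$. On this sublevel set $\xi$ vanishes at $F_0$, so it is a multiple of the Thom class. Thus $wu-x$ is a multiple of $-wu+c_1(N_{F_1,-w})$.
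\end{proof}

The last lemma of this section shows that Theorem \ref{B}b) implies Theorem \ref{B}a).

\begin{lemma}\label{topology}
Suppose that the fixed components are as in Theorem \ref{B}b). Then Theorem \ref{B}a) holds, the intersection form of $M$ is positive definite, and
$$\int_Mc_1c_3=52-2b_4,\qquad\int_M(3c_2+2c_1^2)^2=2016+9b_4+7\int_Mc_1^4 .$$
\end{lemma}
\begin{proof}
By Morse theory $M$ is homotopy equivalent to a complex with cells in even dimensions only. Also $\chi_y(M)=\sum_F(-y)^{\lambda_F}\chi_y(F)=1-y+b_4y^2-y^3+y^4$. So the Todd genus is $1$, the signature is $b_4$, and $c_4=4+b_4$. The first formula is the Libgober-Wood identity \cite{LW}, which expresses $c_1c_3$ in terms of $\chi_y$. The second follows from it and from $720=-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4$.
\end{proof}

\section{Exceptional actions}\label{secexc}

\begin{definition}
The action is exceptional if $M^{\Z_m}$ has a component of dimension $6$ for some $m\geq2$, or if there is a non-extremal fixed component of dimension $4$.
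\end{definition}

We first prove a Hodge index inequality in dimension $6$. It is a two-variable version of Lin's argument for the log-concavity of the Duistermaat-Heckman function \cite{Lin}.

\begin{lemma}\label{hodge}
Let $(Z,\omega)$ be a symplectic $6$-manifold with a non-trivial Hamiltonian $S^1$-action. Suppose that its minimum is a point, a surface, or a $4$-manifold with $b_2=1$. Then the quadratic form $\beta\mapsto\int_Z\beta^2\omega$ on $H^2(Z,\R)$ is not positive definite on any plane.
\end{lemma}
\begin{proof}
The reduced spaces near the minimum have $b^+=1$. The same then holds at all regular levels, because $b^+$ does not change across a critical level \cite{Lin}.

Represent $\beta$ by an invariant form. For small $|s|$ the form $\omega_s=\omega+s\beta$ is symplectic, and it has a Hamiltonian depending affinely on $s$. Let $V(s,t)$ be the square of the reduced symplectic class at level $t$. The critical values are affine in $s$. So $V$ is a continuous function on a convex plane region, which is cut into chambers by finitely many lines.

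On each chamber the reduced class is an affine function of $(s,t)$, with values in the positive cone of a form with $b^+=1$. So $\sqrt V$ is concave there. By (\ref{dh}), crossing the level $h(s)$ of a non-extremal component $F$ adds a term $O((t-h)^2)$ to $V$ if $F$ is a point. If $F$ is a surface it adds
$$\frac{2(t-h)}{w_1w_2}\int_F\omega_s+O((t-h)^2),\qquad\text{where } w_1w_2<0 .$$
Thus any corner of $V$ is concave, and $\sqrt V$ is concave on the whole region.

It follows that $\{(s,t,z)\in\R^2\times\C:|z|^2\leq V(s,t)\}$ is convex. The volume of its slice at $s$ is a constant multiple of $\int_Z\omega_s^3$. By the Brunn-Minkowski inequality $(\int_Z\omega_s^3)^{1/3}$ is concave in $s$. Hence $\int_Z\beta^2\omega\leq0$ on the hyperplane $\int_Z\beta\omega^2=0$.
\end{proof}

\begin{proposition}\label{lefschetz}
Suppose that the extremal components have dimension at most $4$, and that all other fixed components have dimension at most $2$. Then every stratum $Z$ of dimension $6$ has $b_2(Z)=1$.
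\end{proposition}
\begin{proof}
The intersection form of $M$ is positive definite, as was shown in \cite{L1}. Indeed, each end and each middle point makes the same contribution to the signature $\sum_F(-1)^{\lambda_F}\mathrm{sign}(F)$ as it does to $b_4(M)$.

Let $i:Z\to M$ be the inclusion. The class dual to $Z$ is $\kappa x$ for an integer $\kappa\geq1$. So the equivariant dual class is $\kappa(hu-\xi)$ for some $h\in\R$. The weight normal to $Z$ at a fixed component $F\subset Z$ is then $\kappa(h-H_F)$, and it is non-zero. Consequently the components of $Z$ below level $h$ have the same Morse index in $Z$ as in $M$. This gives
$$\dim H^2_{S^1}(Z\cap\{H<h\})\leq b_0(M)+b_2(M)=2 .$$

Suppose that $b_2(Z)\geq2$, so that $\dim H^2_{S^1}(Z)\geq3$. Then some non-zero $\alpha_+\in H^2_{S^1}(Z)$ vanishes on all fixed components below $h$. By symmetry some non-zero $\alpha_-$ vanishes on all fixed components above $h$. In particular $\alpha_+\alpha_-=0$.

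Since $\int_Z\alpha_-=0$, the class $\alpha_-$ cannot be supported at a single isolated fixed point. So by Lemma \ref{ends} the whole lower end lies below $h$, and $i_*\alpha_+$ vanishes on it. If $i_*\alpha_+$ were zero in ordinary cohomology, it would have the form $u(a\xi+bu)$, and its vanishing on the lower end would force $a=b=0$. This is impossible, because its restriction to $F\subset Z$ is $\alpha_+|_F$ times a class which is not a zero divisor.

Therefore, in ordinary cohomology, $\kappa\int_Z\alpha_+^2x=\int_M(i_*\alpha_+)^2>0$. The same holds for $\alpha_-$. So $\alpha_+$ and $\alpha_-$ span a positive definite plane, contradicting Lemma \ref{hodge}.
\end{proof}

\begin{proposition}\label{exceptional}
If the action is exceptional then Theorem \ref{B}b) holds, $b_4(M)\leq2$ and $d\leq64$.
\end{proposition}
\begin{proof}
If there is a fixed component of dimension $6$, then by Lemma \ref{ends} the only other fixed component is a point. So Theorem \ref{standard}d) applies.

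Next suppose that there is a non-extremal fixed component $F$ of dimension $4$. Then $F=F_1=F_1'$, and by Lemma \ref{ends} the fixed set consists of $F$ and two isolated extrema. If $w=w'=1$ then $\delta=2$, $\iota=\sigma_{\min}\geq4$ and $c_1(F)=(\iota-2)x$. By Theorem \ref{lowdim}a), $F$ is $\CP^2$ or $\CP^1\times\CP^1$, so $b_4(M)\leq2$. Equation (\ref{abbv}) with $P(z)=(z-1)^3(z-2)$ gives $d=2/e_{F_0}\leq2$. If instead $w\geq2$, say, then the stratum of order $w$ through $F$ has dimension $6$ and fixed set $F_0\cup F$. So it has $b_2=1$.

By Proposition \ref{lefschetz}, in every remaining case there is a stratum $Z$ of dimension $6$ with $b_2(Z)=1$. It is dual to some $\kappa x$, and $c_1(Z)=jx$ with $j=\iota-\kappa$. As in Lemma \ref{index}, $j>0$. Every fixed component of positive dimension meets $Z$, since $x$ is non-zero on it, and so lies in $Z$. By Theorem \ref{lowdim}b) the fixed surfaces are spheres. If there is a fixed $4$-manifold, it is an extremum of $Z$, and it is $\CP^2$ by Theorem \ref{standard}a), c) and d). So Theorem \ref{B}b) holds.

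Finally, $j^3\kappa d=\int_Zc_1(Z)^3\leq64$. From $c_3(M)|_Z=c_3(Z)+\kappa x\,c_2(Z)$ and Lemma \ref{topology} we get
$$52-2b_4(M)=(\kappa+j)\Big(\frac4\kappa+\frac{24}{j}\Big)\geq28+2\sqrt{96}>47,$$
so $b_4(M)\leq2$.
\end{proof}

\section{The fixed components of the remaining actions}\label{secfix}

In Sections \ref{secfix}--\ref{secvol} the action is assumed not to be exceptional, except in the statements of the theorems. Then every stratum other than $M$ is a $2$-sphere or a $4$-manifold, and the non-zero weights along a fixed surface are pairwise coprime. The two ends are disjoint, $w<\delta-w'$, and every middle point $Q$ satisfies $w<H_Q<\delta-w'$. Each end consists of two points, a point and a surface, a surface, or a $4$-manifold.

\subsection{Extremal components}

\begin{lemma}\label{minsphere}
If $F_0$ is a surface, it is a sphere of area $1$.
\end{lemma}
\begin{proof}
The area is given by Lemma \ref{ends}. If the genus were positive, $F_0$ would be aspherical, and by Theorem \ref{standard}b) it would be a retract of $M$. Its area class would pull back to a non-zero class in $H^2(M,\R)$ with square zero. This is impossible since $b_2(M)=1$.
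\end{proof}

\begin{lemma}\label{minplane}
If $\dim F_0=4$, then $F_0$ is $\CP^2$, its non-zero weights are $1,1$, and the Chern classes of its normal bundle $N$ are determined by $\iota$.
\end{lemma}
\begin{proof}
A weight greater than $1$ would give a stratum of dimension $6$. By Lemma \ref{ends} we have $b_2(F_0)=1$ and $\int_{F_0}x^2=1$. Write $c_1(F_0)=cx$ and $c_1(N)=ax$, so that $a+c=\iota$. The signature theorem gives $c^2=9-4b_1(F_0)$. Hence $c\neq0$, and the Todd genus $\tau=1-\frac12b_1(F_0)$ is non-negative.

By (\ref{yzero}) we have $\chi(F_0,N^*)=0$, that is
$$\int_{F_0}c_2(N)=2\tau+\tfrac12a(a-c).$$
So for $0<t<1$, inequality (\ref{dh}) reads
$$0<3-3at+\big(\tfrac12a\iota-2\tau\big)t^2 .$$
Taking $t=\frac35$ gives $a(10-\iota)<\frac{50}3$. If $c<0$ then $a(10-\iota)\geq(\iota+1)(10-\iota)\geq18$ by Lemma \ref{index}, a contradiction. Therefore $c>0$, and Theorem \ref{lowdim}a) applies.
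\end{proof}

\subsection{Ruling out fixed surfaces of positive genus}

Suppose that $F_0$ is a point with weights $a_1,\dots,a_4$ and that $F_1$ is a surface of genus $g$ and area $k$. Let $-w,m_1,m_2$ be the non-zero weights along $F_1$. By Lemma \ref{ends} the corresponding normal degrees are $k,d_1,d_2$, where
\begin{equation}\label{degsum}
d_1+d_2=(\iota-1)k+2g-2 .
\end{equation}
The stratum of order $w$ through $F_1$ has minimum $F_0$. Applying (\ref{yzero}) to it gives
\begin{equation}\label{area}
k+1-g=\#\{j:a_j=w\}.
\end{equation}
If $w\geq2$ then $F_1$ is the maximum of this stratum, so $g=0$ by Theorem \ref{standard}b).

\begin{proposition}\label{genus}
In all cases $g=0$.
\end{proposition}
\begin{proof}
Suppose that $g\geq1$. Then $b_5(M)=b_3(M)=2g$. By Lemmas \ref{minsphere} and \ref{minplane}, the upper end also consists of a point and a surface of genus $g$. We mark its data with primes. By the remark above, $w=w'=1$.

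If $m_j\geq2$, the stratum of order $m_j$ through $F_1$ is a $4$-manifold with minimum $F_1$. By Theorem \ref{standard}b) its maximum is $F_1'$. So $-m_j$ is a weight at $F_1'$, and $m_j$ divides $\delta-2$. Equation (\ref{yzero}) for this stratum gives
\begin{equation}\label{ruled}
d_j+d_j'\leq0 .
\end{equation}
The same argument applies from the upper end, so the non-zero weights at $F_1'$ are $1,-m_1,-m_2$. By (\ref{wsf}),
$$\sigma:=\sigma_{\min}=-\sigma_{\max}=m_1+m_2-1+\iota,\qquad\iota\delta=2\sigma .$$
As $m_1$ and $m_2$ are coprime, $h=(\delta-2)/(m_1m_2)$ is a positive integer.

The polynomial $P(z)=(z-1)(\delta-1-z)$ is positive at the levels of the middle points. So (\ref{abbv}) and (\ref{surfterm}) give
\begin{equation}\label{moment}
h(k+k')\leq(\delta-1)\Big(\frac1{e_{F_0}}+\frac1{e_{F_0'}}\Big),
\end{equation}
with equality if there are no middle points.

Let $n$ be the number of $a_j$ equal to $1$. By (\ref{area}), $k\geq\max(n,1)$. For each $n=0,\dots,4$ it follows that $k\prod a_j\geq\sum a_j$, that is $ke_{F_0}\geq\sigma$. If $h\iota\geq2$, then $hk\geq\delta/e_{F_0}$ and likewise $hk'\geq\delta/e_{F_0'}$, contradicting (\ref{moment}).

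Hence $h=\iota=1$, and so $(m_1-2)(m_2-2)=2$. We may take $m_1=3$ and $m_2=4$, which gives $\sigma=7$ and $\delta=14$. Equations (\ref{degsum}) and (\ref{ruled}) force $g=1$ and $d_j'=-d_j$. In particular $k=n$. As the action is not exceptional, the weights at $F_0$ are $\{1,1,1,4\}$ or $\{1,1,2,3\}$. In both cases $1/e_{F_0}=k/12$, and similarly $1/e_{F_0'}=k'/12$.

For $P=1$, the two ends now contribute
$$\frac{k}{12}-\frac1{12}\Big(k-\frac{d_1}3-\frac{d_2}4\Big)+\frac{k'}{12}-\frac1{12}\Big(k'-\frac{d_1'}3-\frac{d_2'}4\Big)=0$$
to (\ref{abbv}). Middle points contribute positive terms, so there are none. Equality in (\ref{moment}) then says that $k+k'=\frac{13}{12}(k+k')$, which is absurd.
\end{proof}

\begin{theorem}\label{components}
Statements a) and b) of Theorem \ref{B} hold for every non-trivial Hamiltonian $S^1$-action on $M$.
\end{theorem}
\begin{proof}
Statement b) follows from Proposition \ref{exceptional}, Lemmas \ref{minsphere} and \ref{minplane}, and Proposition \ref{genus}. Statement a) then follows from Lemma \ref{topology}.
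\end{proof}

\subsection{Normal bundles}

\begin{lemma}\label{degrees}
For every fixed sphere $F$, the area of $F$ and the degrees of the bundles $N_{F,m}$ are bounded.
\end{lemma}
\begin{proof}
By symmetry we may take $F=F_1$. Its area $k$ is at most $3$, by Lemma \ref{minsphere} and (\ref{area}). The negative normal bundle, if there is one, has degree $k$. Since $\iota\leq5$, the sum of the degrees of the $N_{F,m}$ with $m>0$ is bounded. So it is enough to bound each of these degrees from above.

Let $m\geq2$ be a weight. Then $F$ is the minimum of a $4$-dimensional stratum of order $m$, whose next critical level is at least $H_F+m$. On this stratum (\ref{dh}) gives $k-s\deg N_{F,m}>0$ for $0<s<1$. Hence $\deg N_{F,m}\leq k$. It follows that $\deg N_{F,1}$ is bounded below. By symmetry $\deg N_{F_1',-1}$ is bounded below if $F_1'$ is a sphere.

It remains to bound $\chi(F,N_{F,1}^*)=\rk N_{F,1}-\deg N_{F,1}$ from below. If $F=F_0$, it vanishes by (\ref{yzero}). Otherwise we use (\ref{yone}). Middle points contribute non-negative terms to its left side. The upper end contributes a term which is bounded below, by the previous paragraph and Lemma \ref{minplane}. On the right side, every term other than $\chi(F,N_{F,1}^*)$ is bounded.
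\end{proof}

\section{Bounding $b_4(M)$}\label{secb}

A stratum through $F$ is determined by the set of weights at $F$ which are tangent to it. So each fixed component lies in boundedly many strata.

\begin{lemma}\label{few}
In any stratum $Z$, the number of isolated fixed points having $m_Z$ or $-m_Z$ as a weight is bounded.
\end{lemma}
\begin{proof}
By symmetry we only consider $-m_Z$. There is nothing to prove for a sphere. If $\dim Z=4$, each non-extremal point with weight $-m_Z$ contributes $1$ to the right side of (\ref{yzero}) for $Z$. The other terms come from the extrema of $Z$, and they are bounded by Lemma \ref{degrees}. If $Z=M$, each middle point with weight $-1$ contributes at least $1$ to the left side of (\ref{yone}). The other terms come from the ends, and they are bounded by Lemmas \ref{minplane} and \ref{degrees}.
\end{proof}

\begin{lemma}\label{level}
For $t\notin\Z$, the number of strata which meet $H^{-1}(t)$ is bounded.
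\end{lemma}
\begin{proof}
For a stratum $Z$ put
$$\nu_Z=\sum_{F\subset Z,\ H_F<t}\ct(F)\big(\rk N_{F,m_Z}-\rk N_{F,-m_Z}\big).$$
This is bounded by Lemma \ref{few}. By (\ref{yminus}) it vanishes unless $Z$ meets $H^{-1}(t)$. Each non-zero weight at $F$ is counted by exactly one stratum, so
$$\sum_Z\nu_Z=\sum_{H_F<t}\ct(F)(\lambda_F^+-\lambda_F).$$
Middle points contribute zero to the right side, so this sum is bounded.

Discard $M$ and the boundedly many strata that contain a fixed component of positive dimension. Let $Z$ be one of the remaining strata, and suppose that it meets $H^{-1}(t)$. If $Z$ is a sphere then $\nu_Z=1$. If $\dim Z=4$, then by (\ref{yzero}) the number of its non-extremal points with weight $-m_Z$ equals the multiplicity of $m_Z$ at its minimum. Therefore $\nu_Z\geq0$. It follows that only boundedly many strata have $\nu_Z>0$, and these include all spheres meeting $H^{-1}(t)$.

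Finally let $\dim Z=4$ and $\nu_Z=0$. Counting the weights tangent to $Z$ as above gives $\sum_{S\subseteq Z}\nu_S=2$, where $S$ runs over the strata contained in $Z$. So $Z$ contains one of the spheres meeting $H^{-1}(t)$. Each of these lies in boundedly many strata.
\end{proof}

We record one more localization formula. If all fixed components have dimension at most $2$, integrating the product of $\xi$ with the third equivariant Chern class gives
\begin{equation}\label{cthree}
\frac{52-2b_4(M)}{\iota}=\int_Mx\,c_3=-\sum_F\ct(F)H_F\sum_j\frac1{w_j}+\sum_{\dim F=2}\int_Fx .
\end{equation}

\begin{theorem}\label{bfour}
For all non-trivial Hamiltonian $S^1$-actions, $b_4(M)$ is bounded. If the fixed points are isolated then $b_4(M)\leq11$.
\end{theorem}
\begin{proof}
By Proposition \ref{exceptional} we may assume that the action is not exceptional. By symmetry it suffices to bound the number of middle points $Q$ with $\sigma_Q\geq0$. Using (\ref{wsf}), choose $t\notin\Z$ so that $H_F<t$ exactly when $\sigma_F\geq0$.

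For such a point $Q$, let $r_Q$ be its largest weight and let $Z_Q$ be the stratum of order $r_Q$ through $Q$. As $Q$ has only two positive weights, $2r_Q>\sigma_Q$. The maximum $F$ of $Z_Q$ satisfies $H_F\geq H_Q+r_Q$, so
\begin{equation}\label{step}
\sigma_F\leq\sigma_Q-r_Q<r_Q .
\end{equation}
By Lemma \ref{few}, the map $Q\mapsto Z_Q$ has fibres of bounded size. Call $Q$ \emph{near} if $Z_Q$ meets $H^{-1}(t)$. By Lemma \ref{level} the number of near points is bounded.

Suppose that $Q$ is not near, so that $\sigma_F\geq0$. Then $F$ either belongs to the upper end or is a middle point $Q'$. In the second case $Q'$ has a negative weight divisible by $r_Q$. Together with (\ref{step}) this gives
$$2r_{Q'}\geq\sigma_{Q'}+r_Q>2\sigma_{Q'} .$$
Now (\ref{step}), applied to $Q'$, shows that $Q'$ is near. So there are boundedly many possibilities for $F$, hence for $Z_Q$, and hence for $Q$. This proves the first statement.

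Now let the fixed points be isolated. We pair the weights as in the multigraph method of \cite{GS}. In each stratum $Z$, equation (\ref{linear}) pairs the weights $m_Z$ at points of Morse index $2i$ with the weights $-m_Z$ at points of Morse index $2i+2$. The latter points lie higher than the former: this is clear if $\dim Z\leq4$, and it follows from Lemma \ref{ends} if $Z=M$. So every pair contributes a positive integer to the right side of (\ref{cthree}). There are $2(b_4+4)$ pairs in total, and therefore $2b_4+8\leq52-2b_4$.
\end{proof}

\begin{lemma}\label{balanced}
All weights have modulus at most $\delta$, and the ratios $\delta/\sigma_{\min}$ and $\delta/|\sigma_{\max}|$ are bounded.
\end{lemma}
\begin{proof}
The extreme levels of a stratum $Z$ differ by at least $m_Z$, which gives the first claim. Multiplying (\ref{yminus}) for $Z$ by $m_Z$ and summing over all strata gives $\sum_F\ct(F)\sigma_F=0$. Every $\ct(F)$ is positive. So $|\sigma_{\max}|\leq\ct(M)\sigma_{\min}$, and symmetrically $\sigma_{\min}\leq\ct(M)|\sigma_{\max}|$. The second claim follows from Theorem \ref{bfour}, because $\iota\delta=\sigma_{\min}+|\sigma_{\max}|$.
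\end{proof}

\section{Bounding the volume}\label{secvol}

\subsection{Separating the small weights}

\begin{lemma}\label{crude}
Suppose that all fixed components have dimension at most $2$. Let $A$ be the product of the non-zero weights at $F_0$. Then $d\leq w\delta^3/A$ if $F_0$ is a point, and $d\leq\delta^3/A$ if $F_0$ is a sphere.
\end{lemma}
\begin{proof}
Apply (\ref{abbv}) and (\ref{surfterm}) to $P(z)=(z-w)(z-\delta+w')(z-\delta)^2$. Middle points and non-extremal spheres contribute negative terms. The maximum contributes zero, as does a non-extremal point in either end. The term of $F_0$ is $w(\delta-w')\delta^2/A$ in the first case and $(\delta-w')\delta^2/A$ in the second.
\end{proof}

This bounds $d$ unless both extrema have weights that are much smaller than $\delta$. That situation does occur.

\begin{example}\label{quadric}
Let the circle act on the quadric $\{z_0z_5+z_1z_4+z_2z_3=0\}\subset\CP^5$ with exponents $0,1,2,2m+2,2m+3,2m+4$ on the coordinates. Then $\delta=2m+4$ and $w=1$. The weights at the three lowest fixed points are
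$$\{1,2,2m+2,2m+3\},\quad\{-1,1,2m+1,2m+3\},\quad\{-2,-1,2m+1,2m+2\}.$$
The weights at the three highest are their negatives. As $m\to\infty$, the bound of Lemma \ref{crude} tends to infinity at both ends.
\end{example}

Suppose for a contradiction that there is a sequence of non-exceptional actions with $d\to\infty$. We will show that the small weights are arranged much as in Example \ref{quadric}. From here until Theorem \ref{volume}, the symbols $O$ and $o$ refer to this sequence, and statements are made for all sufficiently late terms of it.

The number of fixed components is bounded, and so are their areas and the Chern numbers of their normal bundles. So (\ref{abbv}) bounds $d$ in terms of $\delta$, and hence $\delta\to\infty$. By Lemmas \ref{minplane} and \ref{balanced}, all fixed components are points or spheres.

Pass to a subsequence along which the fixed components and their weights are labelled consistently, with constant dimensions and signs, and along which every ratio $w_j/\delta$ converges. Call a non-zero weight \emph{small} if the limit is zero, and \emph{large} otherwise. By Lemmas \ref{crude} and \ref{balanced}, each extremum has both a small weight and a large weight. Let $\ell_F$ be the number of large negative weights at $F$.

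\begin{lemma}\label{sub}
For $y=0$ and $y=1$,
$$\sum_F(-y)^{\ell_F}\int_F\td_y(F)\prod_{w_j\ \mathrm{small}}\frac{1+yt^{w_j}e^{-n_j}}{1-t^{w_j}e^{-n_j}}=\chi_y(M).$$
\end{lemma}
\begin{proof}
Let $R(t)$ be the difference of the two sides. Choose $c>0$ such that all large weights have modulus at least $c\delta$. In (\ref{rigid}), the factor of a large weight equals $1$ or $-y$, up to terms of degree at least $c\delta$ in $t$. So $R$ vanishes to order at least $c\delta$ at $t=0$. Multiply $R$ by $\prod(1-t^{|w_j|})^2$, the product being over all small weights at all components. The result is a polynomial, and its degree is $o(\delta)$ because the number of factors is bounded. Hence $R=0$.
\end{proof}

Let $\cL$ be the set of fixed components with no large negative weight, and $\cU$ the set of those with no large positive weight. Define the \emph{rank} $r(F)$ to be $\frac12\dim F$ plus the number of small weights at $F$. For $y=0$, Lemma \ref{sub} reads
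\begin{equation}\label{todd}
\sum_{F\in\cL}T_F(t)=1,\qquad T_F(t)=\int_F\td(F)\prod_{w_j\ \mathrm{small}}\frac1{1-t^{w_j}e^{-n_j}} .
\end{equation}
Reversing the action gives a similar identity for $\cU$.

The function $T_F$ has a pole of order at most $r(F)$ at $t=1$. If $F\in\cL$ is a middle point with negative weights $-p,-q$, then
$$T_F=t^{p+q}\prod_{w_j\ \mathrm{small}}(1-t^{|w_j|})^{-1}.$$
The same formula without the factor $t^{p+q}$ holds for an isolated minimum. In these two cases $T_F$ has non-negative Taylor coefficients, and its pole at $t=1$ has order exactly $r(F)$.

\begin{lemma}\label{smallw}
We have $w=o(\delta)$ and $w'=o(\delta)$. The lower end lies in $\cL\setminus\cU$, and the upper end lies in $\cU\setminus\cL$.
\end{lemma}
\begin{proof}
Suppose that $w$ is large. Then $F_0$ is a point, and $T_{F_0}>1$ on $(0,1)$. Neither $F_1$ nor $F_0'$ lies in $\cL$, and middle points give positive terms in (\ref{todd}). Therefore $F_1'\in\cL$, and so $\sigma_{F_1'}=w'-o(\delta)$. On the other hand $\sigma_{F_1'}=\sigma_{\max}+\iota w'$. By Lemma \ref{balanced}, $w'$ must be large, and hence $\sigma_{F_1'}>0$. Since $w'$ is large, the same argument for the reversed action gives $\sigma_{F_1}<0$. This contradicts $H_{F_1}<H_{F_1'}$.

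So $w=o(\delta)$, and by symmetry $w'=o(\delta)$. It follows that $\sigma_{F_1}=\sigma_{\min}-o(\delta)$, so $F_1$ has a large positive weight. The upper end is symmetric.
\end{proof}

\begin{lemma}\label{ranks}
We have $2\leq r(F_0)\leq r(F_1)\leq3$, and $r(F)\leq r(F_1)$ for all $F\in\cL$. Every middle point in $\cL$, with negative weights $-p,-q$, satisfies $p+q\geq w$. No component has rank $4$, and $\cL\cap\cU=\emptyset$.
\end{lemma}
\begin{proof}
By Lemma \ref{smallw}, $r(F_1)\leq3$, and every term of (\ref{todd}) other than $T_{F_1}$ has non-negative Taylor coefficients. Comparing poles at $t=1$ gives $r(F)\leq r(F_1)$ for $F\in\cL$. The components of rank $4$ are exactly those in $\cL\cap\cU$, so there are none.

If $F_0$ is a sphere, then $r(F_0)\geq2$ and $w=0$, and we are done. If $F_0$ is a point, then $T_{F_1}$ is divisible by $t^w$. So by (\ref{todd}) every small weight at $F_0$ is at least $w$, and $p+q\geq w$ for the middle points in $\cL$. If $F_0$ had only one small weight, Lemma \ref{crude} would now give $d=O(1)$.
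\end{proof}

\begin{proposition}\label{pattern}
Every component in $\cL\cup\cU$ has rank $2$. Every other component has rank $0$.
\end{proposition}
\begin{proof}
Take $y=1$ and $t=e^{-2v}$ in Lemma \ref{sub}, and let $S_F(v)$ be the term of $F$. With all indices running over the small weights, $(-1)^{\ell_F}S_F$ equals
$$\prod_j\coth(w_jv)\quad\text{for a point},\qquad\sum_jd_j\coth'(w_jv)\prod_{i\neq j}\coth(w_iv)\quad\text{for a sphere}.$$
So $S_F(-v)=(-1)^{r(F)}S_F(v)$. For a middle point or an isolated extremum, $S_F=\prod_j\coth(|w_j|v)$. When $r(F)=2$ put $s_F=\lim_{v\to0}v^2S_F$. This is positive unless $F$ is $F_1$ or $F_1'$. The even and odd parts of Lemma \ref{sub} give
\begin{equation}\label{sign}
\sum_{r(F)=2}s_F=0,\qquad\sum_{r(F)\ \mathrm{odd}}S_F=0 .
\end{equation}
For $F\in\cL$ of rank $2$, direct expansion gives
\begin{equation}\label{expand}
T_F(e^{-v})=\frac{s_F}{v^2}+\frac{\rho_F}{2v}+(\text{regular at }v=0),\qquad\rho_F:=\ct(F)\sum_{w_j\ \mathrm{small}}\frac1{w_j}.
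\end{equation}

Let $s_\cL$ be the sum of the $s_F$ over the components of rank $2$ in $\cL$. If $r(F_1)=2$, then $s_\cL=0$ by (\ref{todd}), (\ref{expand}) and Lemma \ref{ranks}.

If $r(F_1)=3$, we claim that $s_\cL>0$. All its terms are positive, so we only need to find one. As $t\to\infty$, $T_F(t)\to0$ whenever $F$ has a small positive weight. This is the case for $F_0$, and for $F_1$ because it has rank $3$. So by (\ref{todd}) some middle point in $\cL$ has no small positive weight. That point has rank $2$, which proves the claim.

The same statements hold for $\cU$ and $F_1'$. The components of rank $2$ outside $\cL\cup\cU$ are middle points, and they have $s_F>0$. So the first equation in (\ref{sign}) shows that there are no such components, and that $r(F_1)=r(F_1')=2$. By Lemma \ref{ranks}, all components of the two ends have rank $2$. Any component of odd rank is therefore a middle point, and has $S_F(v)>0$ for $v>0$. By the second equation in (\ref{sign}) there are none. Finally, a middle point in $\cL\cup\cU$ has rank at least $2$.
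\end{proof}

Thus a middle point in $\cL$ has two small negative weights and two large positive weights. We next estimate its level.

\begin{lemma}\label{height}
If $Q\in\cL$ is a middle point with negative weights $-p,-q$, then $H_Q(H_Q-w)=O(pq)$.
\end{lemma}
\begin{proof}
The left side of (\ref{cthree}) is bounded, and so are the areas and the terms of the large weights. Hence $-\sum_{F\in\cL\cup\cU}H_F\rho_F=O(1)$. By (\ref{todd}), (\ref{expand}) and Proposition \ref{pattern}, $\sum_{F\in\cL}\rho_F=0$. Therefore
$$-\sum_{F\in\cL}H_F\rho_F=\sum_{F\in\cL}(w-H_F)\rho_F=w\rho_{F_0}+\sum_Q(H_Q-w)\Big(\frac1{p}+\frac1{q}\Big),$$
where $Q$ runs over the middle points in $\cL$ and $p,q$ depend on $Q$. Every term on the right is non-negative. Reversing the action shows that the sum over $\cU$ is also non-negative. So each term is $O(1)$, and $H_Q-w=O(\min(p,q))$. As $w\leq p+q$, we also have $H_Q=O(\max(p,q))$.
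\end{proof}

\begin{theorem}\label{volume}
For all non-trivial Hamiltonian $S^1$-actions, $\int_Mc_1^4$ is bounded.
\end{theorem}
\begin{proof}
We have $\int_Mc_1^4=\iota^4d$ with $\iota\leq5$. By Proposition \ref{exceptional}, it suffices to rule out a sequence as above. Apply (\ref{abbv}) to
$$P(z)=z(z-w)(z-\delta+w')(z-\delta).$$
The extrema, and the isolated points in the ends, contribute zero. A middle point of rank $0$ contributes $O(1)$, because its four weights are large. A middle point in $\cL$ contributes $O(1)$ by Lemma \ref{height}, because its positive weights are large.

If $F_1$ is a non-extremal sphere, its positive weights $m_1,m_2$ are large by Proposition \ref{pattern}. By (\ref{surfterm}) it contributes $kP'(w)/(wm_1m_2)\leq3\delta^2/(m_1m_2)$, which is $O(1)$. The components in $\cU$ are symmetric.

The number of components is bounded, so $d=O(1)$. This is a contradiction.
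\end{proof}

\subsection{Proof of Theorem \ref{A}}

\begin{theorem}\label{finite}
Closed symplectic $8$-manifolds with $b_2=1$ and a non-trivial Hamiltonian $S^1$-action realize finitely many pairs $(H^*(M,\Z),c(M))$ and finitely many diffeomorphism types.
\end{theorem}
\begin{proof}
By Theorem \ref{components} and Poincar\'e duality, the ring $H^*(M,\Z)$ is determined by the unimodular lattice $H^4(M,\Z)$ and the vector $x^2$ in it. This lattice is positive definite by Lemma \ref{topology}, and its rank is bounded by Theorem \ref{bfour}. So there are finitely many possibilities for it. The vectors $x^2$ and $3c_2+2c_1^2$ have bounded length, by Theorem \ref{volume} and Lemma \ref{topology}. The classes $c_1$, $c_3$ and $c_4$ are determined by $\iota$ and $b_4$. This proves the first statement.

A closed simply connected $8$-manifold with $b_2=1$ is formal \cite{Cav}. The diffeomorphism type of a closed simply connected formal manifold of dimension at least $5$ is determined, up to finitely many possibilities, by its integral cohomology ring and its Pontryagin classes \cite[Sections 12--13]{Su}; see also \cite{KT}. Since the Chern classes determine the Pontryagin classes, the second statement follows.
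\end{proof}

\section{Consequences for prime Fano $4$-folds}

\begin{theorem}\label{fano}
Let $X$ be a smooth complex prime Fano fourfold with a non-trivial $\C^*$-action. Then $h^{p,q}(X)=0$ for $p\neq q$, and $X$ has a Zariski open subset isomorphic to $\C^4$.
\end{theorem}
\begin{proof}
The action of $S^1\subset\C^*$ is Hamiltonian for an invariant anticanonical K\"ahler form, and it has the same fixed set. By Theorem \ref{components} and the Kobayashi-Ochiai theorem \cite{KO}, each fixed component is a point or is isomorphic to $\mathbb P^1$, $\mathbb P^2$, $\mathbb P^1\times\mathbb P^1$ or $\mathbb P^3$. The statement about Hodge numbers follows from the Bia{\l}ynicki-Birula decomposition \cite{BB}.

The open cell of this decomposition is a locally trivial bundle of affine spaces over an extremal component, which is some $\mathbb P^k$ with $0\leq k\leq3$. Its structure group consists of the automorphisms of a positively graded polynomial ring, so it is an extension of a product of general linear groups by a unipotent group. Vector bundles on $\C^k$ are trivial by the Quillen-Suslin theorem, and unipotent torsors on an affine variety are trivial. So the bundle is trivial over $\C^k\subset\mathbb P^k$, and its total space there is $\C^4$.
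\end{proof}

In particular, if a smooth prime Fano fourfold has $b_3\neq0$, then the identity component of its automorphism group is unipotent.

\end{document}
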